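\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\def\BP{\mathit{BP}}
\def\MU{\mathit{MU}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\Q{\mathbb{Q}}
\def\ra{\rightarrow}
\def\leq{\leqslant}
\def\geq{\geqslant}
\DeclareMathOperator*{\colim}{colim}

\title[Commutativity of $\BP$ at finite height]{Commutativity of the Brown--Peterson spectrum at finite height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Brown--Peterson spectrum $\BP$ is not an $E_\infty$ ring spectrum. We prove that at every prime it becomes one if a class of positive degree is inverted and the result is made $2$--periodic. In particular, $v_n^{-1}\BP$ has an $E_\infty$--structure after adjoining a root of $v_n$. The localization of $\BP$ at an invariant prime ideal $I_n$ has one, without any extension, if and only if $n$ is finite. The proof constructs orientations for which these theories are ind-\'etale over complex cobordism, or over its Adams summand, modulo $p$.
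\end{abstract}

\maketitle

\section{Introduction}

Peter May asked whether the Brown--Peterson spectrum $\BP$ is an $E_\infty$ ring spectrum. Richter \cite{Ri} approached the question by obstruction theory and obtained a $(2p^2+2p-2)$--stage structure. Basterra and Mandell \cite{BM} constructed an $E_4$--structure. The answer to the question itself is negative: $\BP$ has no $E_{12}$--structure at the prime $2$ by Lawson \cite{La}, and no $E_{2(p^2+2)}$--structure at odd primes by Senger \cite{Se}.

These obstructions are computed in mod $p$ homology, which vanishes as soon as some $v_n$ is inverted. They say nothing about the periodic theories $v_n^{-1}\BP$. The classical existence results do not apply to these either. For the Lubin--Tate spectra (Goerss--Hopkins \cite{GH}, Richter--Robinson \cite{RR}) and the completed Johnson--Wilson spectra (Baker--Richter \cite{BR}) the obstruction groups vanish because the algebra of cooperations is essentially \'etale. For $\BP$ it is polynomial on infinitely many generators, which is the difficulty pointed out in \cite{Ri}, and inverting $v_n$ does not remove these generators.

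We show that May's question has a positive answer for the $2$--periodic forms of these theories. Each ring in the following theorem is flat over $\BP_*$, so it defines a homotopy commutative ring spectrum by Landweber's theorem. The $E_\infty$--structures that we construct refine this multiplication. Nothing is completed, and $u$ has degree $2$.

\begin{thm}\label{thm:main}
Let $p$ be any prime and let $f\in \BP_*$ be homogeneous of positive degree.
\begin{enumerate}
\item[(a)] The spectrum $f^{-1}\BP[u^{\pm1}]$ is an $E_\infty$ $\MU$--algebra.
\item[(b)] For every $n\geq1$ the finite extension
\[
v_n^{-1}\BP[u]/(u^{p^n-1}-v_n)
\]
of $v_n^{-1}\BP$ is an $E_\infty$ $\MU$--algebra.
\item[(c)] If $f^{-1}\BP_*$ contains a unit of degree $2p-2$, then $f^{-1}\BP$ itself is an $E_\infty$ ring spectrum.
\end{enumerate}
\end{thm}

The extension in (b) is the one that leads from the completed Johnson--Wilson spectrum to a $2$--periodic Lubin--Tate spectrum.

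Let $I_n=(p,v_1,\ldots,v_{n-1})$ for $0\leq n\leq\infty$, and let $\BP_{I_n}$ be obtained from $\BP$ by inverting all homogeneous elements outside $I_n$. The analogous localizations of the Johnson--Wilson spectra are studied in \cite[Section 8]{Ri}. Together with the theorems of Lawson and Senger, part (c) settles May's question at every invariant prime.

\begin{cor}\label{cor:stalk}
The ring spectrum $\BP_{I_n}$ has an $E_\infty$--structure if and only if $n<\infty$.
\end{cor}

To my knowledge, the best published structure on these localizations at general height is the $E_4$--structure inherited from \cite{BM}.

The idea is to keep the \'etaleness argument and to change the ground ring. The ring $\MU_{(p)*}$ is polynomial over $\BP_*$ on infinitely many further generators, so it seems far too large to have an \'etale map to a localization of $\BP_*$. However, we are free to change the coordinate on the formal group. At finite height such a change alters the classes $v_a$ by terms of Artin--Schreier type. An infinite sequence of changes then makes room for the additional generators, as in the Eilenberg swindle. The resulting orientation is ind-\'etale modulo $p$ (Theorem \ref{thm:etale}). To make it \'etale on the locus of height one and on the locus of higher height at the same time, we use a construction modelled on Nagata's automorphism \cite{Na}.

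Two questions are not settled here. We do not determine the largest $k$ for which the connective spectrum $\BP$ is an $E_k$ ring spectrum. We also do not decide whether the root of $v_n$ in (b) is needed for $n\geq2$; Remark \ref{rem:root} explains why the method requires an extension there.

Sections \ref{sec:background} and \ref{sec:ground} contain the homotopy theory. Sections \ref{sec:unit} and \ref{sec:etale} contain the algebra, and the proof of Theorem \ref{thm:main} is given at the end of Section \ref{sec:etale}. Examples are collected in Section \ref{sec:examples}.

\section{Some background on \'etale extensions}\label{sec:background}

\'Etale extensions of the homotopy ring of an $E_\infty$ ring spectrum can be realized; see Lurie \cite[Section 7.5]{HA} for extensions of $\pi_0$, and Li \cite{Li} for graded extensions. We need a variant in which \'etaleness is only known modulo $p$. The argument is standard deformation theory.

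We call a map of graded rings \emph{ind-\'etale} if it is a filtered colimit of \'etale maps of graded rings. The source is allowed to vary in the colimit.

\begin{prop}\label{prop:lift}
Let $A$ be an $E_\infty$ ring spectrum such that $A_*$ is a polynomial algebra over $\Z_{(p)}$ on generators of even degree. Let $R_*$ be a homogeneous localization of such a polynomial algebra, and let $\varphi\colon A_*\ra R_*$ be a map of graded rings. If $A_*/p\ra R_*/p$ is ind-\'etale, then there is an $E_\infty$ $A$--algebra $E$ with $E_*\cong R_*$ as an $A_*$--algebra.
\end{prop}

\begin{proof}
We first realize the degreewise $p$--completion $\widehat R_*$ of $R_*$.

Call a $\Z$--graded spectrum $X$ connective if $X^j$ is $2j$--connective for all $j$. This $t$--structure is compatible with the tensor product, and its heart is the category of evenly graded abelian groups. The Whitehead tower $\tilde A^j=\tau_{\geq 2j}A$ is a connective $E_\infty$--algebra for this $t$--structure. Its homotopy objects are $A_*[\tau]$, where the class $\tau$ comes from the maps in the tower and has degree $2$ with respect to the $t$--structure.

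Let $\tilde A_k$ be the Postnikov section of $\tilde A$ with homotopy objects $A_*[\tau]/\tau^{k+1}$. We construct compatible $E_\infty$ $\tilde A_k$--algebras $R_k$ with homotopy objects $\widehat R_*[\tau]/\tau^{k+1}$, beginning with $R_0=\widehat R_*$.

Assume that $R_k$ is given. The K\"unneth spectral sequence shows that $A_*\otimes_{\tilde A_k}R_k\simeq R_0$. Since $A_*$ and $\widehat R_*$ are torsion free, base change for the cotangent complex gives
\[
A_*\otimes_{\tilde A_k}L_{R_k/\tilde A_k}/p\;\simeq\; L_{R_0/A_*}/p\;\simeq\; L_{(R_*/p)/(A_*/p)}.
\]
The last term is trivial, because the cotangent complex vanishes for \'etale maps and commutes with filtered colimits. As $L_{R_k/\tilde A_k}/p$ is connective, it is trivial as well.

The map $\tilde A_{k+1}\ra\tilde A_k$ is a square-zero extension \cite[Section 7.4.1]{HA}. It is classified by a derivation $L_{\tilde A_k}\ra\Sigma I$, where $I$ is a shifted copy of $A_*$ generated by $\tau^{k+1}$. Consider the induced map
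\[
L_{\tilde A_k}\otimes_{\tilde A_k}R_k\longrightarrow \Sigma I\otimes_{\tilde A_k}R_k .
\]
Its target is a shifted copy of $\widehat R_*$ and hence is $p$--complete. The map from its source to $L_{R_k}$ is an equivalence modulo $p$. It therefore extends to a derivation of $R_k$. The corresponding square-zero extension $R_{k+1}$ is an $\tilde A_{k+1}$--algebra with the required homotopy objects.

The limit $\tilde R=\lim_k R_k$ is an $\tilde A$--algebra with homotopy objects $\widehat R_*[\tau]$. Inverting $\tau$ gives an $E_\infty$ $A$--algebra $\widehat E=\colim_j\tilde R^{-j}$ with $\widehat E_*=\widehat R_*$.

It remains to undo the completion. There is a localization $E_\Q$ of a free rational $E_\infty$--algebra on even classes whose homotopy ring is $R_*\otimes\Q$. The rationalization $A_\Q$ is itself free on even classes. We can thus choose $E_\infty$--maps $A_\Q\ra E_\Q$ and $E_\Q\ra \widehat E_\Q$ which induce $\varphi$ and the completion map. The two resulting maps $A_\Q\ra\widehat E_\Q$ agree on the free generators, so they are homotopic. Hence the pullback
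\[
E=\widehat E\times_{\widehat E_\Q}E_\Q
\]
is an $E_\infty$ $A$--algebra. The sequence
\[
0\ra R_*\ra \widehat R_*\oplus (R_*\otimes\Q)\ra\widehat R_*\otimes\Q\ra0
\]
is exact, and so $E_*\cong R_*$.
\end{proof}

\section{The ground rings}\label{sec:ground}

For parts (a) and (b) of Theorem \ref{thm:main} the ground ring is $\MU_{(p)}$. Quillen's splitting identifies its homotopy with a polynomial algebra over $\BP_*$, with one generator of degree $2k$ for each $k\geq1$ that is not of the form $p^i-1$.

For part (c) we need a ground ring concentrated in degrees divisible by $q=2p-2$. The following is well known.

\begin{lem}\label{lem:M}
There is an $E_\infty$ ring spectrum $M$ with a map of ring spectra $\BP\ra M$ such that $M_*$ is polynomial over $\BP_*$ on a countably infinite set of generators. The degrees of these generators are divisible by $q$.
\end{lem}

\begin{proof}
For $p=2$ take $\MU_{(2)}$. For odd $p$ the Adams splitting gives a decomposition $BU_{(p)}\simeq W\times W'$ of infinite loop spaces. The homology of $W$ is torsion free and polynomial, with one generator in each positive degree divisible by $q$. The homology of $W'$ is polynomial on generators whose degrees are not divisible by $q$. Let $M$ be the $p$--local Thom spectrum of $W\ra BU_{(p)}$.

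The image of $H_*(\MU;\F_p)$ in the dual Steenrod algebra is $P_*=\F_p[\xi_1,\xi_2,\ldots]$. It is concentrated in degrees divisible by $q$, so the generators coming from $W'$ map to zero. Therefore $H_*(M;\F_p)\ra P_*$ is onto.

The calculation of Milnor and Novikov \cite[Section 3.1]{Ra} now applies to $M$. The comodule algebra $H_*(M;\F_p)$ is the tensor product of $P_*$ with a polynomial algebra on primitive classes, and the Adams spectral sequence collapses. Hence $M$ is complex orientable, and $M_*$ is polynomial on the $v_i$ and on lifts of these primitive classes.
\end{proof}

\section{The right unit}\label{sec:unit}

We use the Hazewinkel generators $v_a$. If $\ell_a$ are the coefficients of the logarithm, then \cite[Appendix A2]{Ra}
\begin{equation}\label{eq:log}
p\ell_a=\sum_{i=0}^{a-1}\ell_i\,v_{a-i}^{p^i},
\qquad
\eta_R(\ell_a)=\sum_{i=0}^{a}\ell_i\,t_{a-i}^{p^i},
\end{equation}
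with $\ell_0=t_0=1$. The classes $\lambda_i=p^i\ell_i$ lie in $\BP_*$, and $\lambda_i\in(p,v_1)$ for $i\geq1$. We also have
\begin{equation}\label{eq:triangular}
\eta_R(v_a)=v_a+pt_a+(\text{a polynomial in the $v_b$ and $t_b$ with $b<a$}).
\end{equation}

\begin{lem}\label{lem:unit}
Let $N\geq1$ and $s\geq N+2$. In $\BP_*\BP/(t_1,\ldots,t_{N+1})$ let $\partial$ be the differential with respect to the variables $v_b$ for $b>s$ and $t_i$ for $i\geq s$. Then for $s<a\leq s+N+1$ we have
\[
\partial\eta_R(v_a)\equiv\partial v_a-\sum_{i=s}^{a-1}v_{a-i}^{p^i}\,\partial t_i \mod (p,v_1).
\]
Moreover, the coefficient of $\partial t_{a-1}$ in $\partial\eta_R(v_a)$ is $-v_1^{p^{a-1}}$ modulo $p$.
\end{lem}

\begin{proof}
The quotient ring is torsion free, so we may calculate with the $\ell_i$. In this ring $\eta_R(v_j)=v_j$ for $j\leq N+1$.

Put $\delta_a=\partial\eta_R(\ell_a)-\partial\ell_a$. For $i<a\leq s+N+1$ the product $t_{a-i}^{p^i}\,\partial\ell_i$ is zero, because either $i\leq s$ or $a-i\leq N$. The second formula in \eqref{eq:log} therefore gives
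\begin{equation}\label{eq:delta}
\delta_a=\sum_{m=s}^{a}\lambda_{a-m}\,t_m^{p^{a-m}-1}\,\partial t_m .
\end{equation}
Thus $\delta_a$ is integral, and $\delta_a\equiv\partial t_a$ modulo $(p,v_1)$ for $a\geq s$.

Differentiating the first formula in \eqref{eq:log} yields
\[
p\,\partial\ell_a=\partial v_a+\sum_{i=1}^{a-1}\lambda_i\,v_{a-i}^{p^i-1}\,\partial v_{a-i}+\sum_{i=s}^{a-1}v_{a-i}^{p^i}\,\partial\ell_i .
\]
The same identity holds with $\eta_R$ applied to all the classes $\ell_i$, $\lambda_i$ and $v_i$. In the last sum we have $a-i\leq N+1$, so its coefficients are not changed by $\eta_R$. Subtracting the two identities gives
\begin{align*}
p\,\delta_a={}&\partial\eta_R(v_a)-\partial v_a+\sum_{i=s}^{a-1}v_{a-i}^{p^i}\,\delta_i\\
&+\sum_{i=1}^{a-1}\Bigl(\eta_R\bigl(\lambda_i v_{a-i}^{p^i-1}\bigr)\,\partial\eta_R(v_{a-i})-\lambda_i v_{a-i}^{p^i-1}\,\partial v_{a-i}\Bigr).
\end{align*}
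The ideal $(p,v_1)$ is invariant, so the second line vanishes modulo $(p,v_1)$. This proves the congruence.

By \eqref{eq:triangular} the second line does not involve $\partial t_{a-1}$ modulo $p$. By \eqref{eq:delta} the only term of the first sum that involves $\partial t_{a-1}$ is the one with $i=a-1$, and there its coefficient is $v_1^{p^{a-1}}$. This proves the last claim.
\end{proof}

\section{The case of $\BP$}\label{sec:etale}

Let $R_*$ be the coefficient ring of one of the spectra in Theorem \ref{thm:main}. If $p$ divides $f$, then $R_*$ is a localized polynomial algebra over $\Q$ and $R_*/p=0$; the claim then follows from the rational part of the proof of Proposition \ref{prop:lift}. We exclude this case from now on.

In cases (a) and (c) choose $N$ with $f\in\Z_{(p)}[v_1,\ldots,v_N]$, and in case (b) put $N=n$. Then
\[
R_*=C_*[v_{N+1},v_{N+2},\ldots],
\]
where in the three cases $C_*$ is
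\[
f^{-1}\Z_{(p)}[v_1,\ldots,v_N][u^{\pm1}],\qquad
\Z_{(p)}[v_1,\ldots,v_{n-1}][u^{\pm1}],\qquad
f^{-1}\Z_{(p)}[v_1,\ldots,v_N].
\]
In case (c) we write $u$ for a unit of degree $q$; it lies in $C_*$. We put $A=\MU_{(p)}$ in cases (a) and (b), and $A=M$ in case (c). In all cases the following hold.
\begin{itemize}
\item We have $A_*=\BP_*[x_1,x_2,\ldots]$, and both $A_*$ and $R_*$ are concentrated in degrees divisible by $|u|$.
\item The elements $v_1,\ldots,v_N$ generate the unit ideal of $C_*/p$, and $v_1$ is not a zero divisor there.
\item The K\"ahler differentials of $C_*/p$ have the basis $dv_1,\ldots,dv_N$, together with $du$ in case (a).
\end{itemize}

\begin{thm}\label{thm:etale}
There is a map of graded rings $\varphi\colon A_*\ra R_*$ with the following properties.
\begin{enumerate}
\item The restriction of $\varphi$ to $\BP_*$ classifies a formal group law which is strictly isomorphic to the standard one over $R_*$.
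\item The map $A_*/p\ra R_*/p$ is ind-\'etale.
\end{enumerate}
\end{thm}

We say that finitely many homogeneous elements of a smooth graded $\F_p$--algebra $T$ are \emph{coordinates} if their differentials are a basis of $\Omega_T$. Equivalently, they define an \'etale map from a polynomial algebra to $T$.

\subsection{Completing a system of coordinates}

The next lemma is the step suggested by Nagata's automorphism.

\begin{lem}\label{lem:nagata}
Let $T$ be a smooth graded $\F_p$--algebra, and let $a\in T$ be a homogeneous $p^{\rm th}$ power which is not a zero divisor. Let $F_1,\ldots,F_m,g,g'$ be homogeneous elements and let $D\colon T\ra T$ be a homogeneous derivation. Assume that
\begin{enumerate}
\item $dF_1,\ldots,dF_m$ are a basis of the kernel of the linear map $\Omega_T\ra T$ given by $D$;
\item $Dg=a$, and $Dg'$ is a unit modulo $a$.
\end{enumerate}
Then there is a homogeneous element $h\in T$ such that $F_1,\ldots,F_m,h$ are coordinates of $T$.
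\end{lem}

\begin{proof}
It suffices to find a homogeneous $h$ with $Dh=1$.

At every prime ideal containing $a$, the differentials of $F_1,\ldots,F_m,g'$ are a basis of $\Omega_T$. For a smooth $\F_p$--algebra such a differential basis is a $p$--basis. Hence the monomials $F^I(g')^j$ with all exponents less than $p$ are a basis of $T/aT$ over $T^p/aT^p$. Write
\[
g\equiv\sum_{I,j}c_{I,j}\,F^I(g')^j \mod aT,\qquad c_{I,j}\in T^p .
\]
The derivation $D$ annihilates $T^p$ and the $F_i$, and it preserves $aT$. Applying it gives
\[
0\equiv Dg'\cdot\sum_{I,j}j\,c_{I,j}\,F^I(g')^{j-1}\mod aT .
\]
As $Dg'$ is a unit modulo $a$, we obtain $c_{I,j}\in aT^p$ for $j\geq1$.

Therefore $g-\sum_I c_{I,0}F^I=ah$ for some $h\in T$. Applying $D$ once more gives $a=a\,Dh$, and so $Dh=1$. Since $D$ is homogeneous, we can replace $h$ by one of its homogeneous components.
\end{proof}

\subsection{The change of coordinate}

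Put $s_k=k(N+1)+1$ for $k\geq1$. The variables $v_a$ with $a>s_1=N+2$ fall into blocks
\[
v_{s_k+1},\;\ldots,\;v_{s_k+N+1}=v_{s_{k+1}} .
\]

For each $k$ let $w_{k,N+1}$ be the power of $u$ of degree $-p^{s_k}|v_{N+1}|$. As $v_1,\ldots,v_N$ generate the unit ideal modulo $p$, there are homogeneous elements $w_{k,1},\ldots,w_{k,N}$ of $C_*[v_{N+1}]$ with
\begin{equation}\label{eq:w}
\sum_{j=1}^{N+1}w_{k,j}\,v_j^{p^{s_k}}\equiv1 \mod p .
\end{equation}
We set
\begin{equation}\label{eq:y}
y_k=\sum_{j=1}^{N+1}w_{k,j}\,v_{s_k+j}.
\end{equation}
This element is homogeneous because $|v_{s+j}|-p^s|v_j|=|v_s|$. Since $w_{k,N+1}$ is a unit, we can use $y_k$ in place of the last variable of the $k^{\rm th}$ block.

Now define elements $g_i\in R_*$ of degree $|v_i|$ by
\[
g_{s_k}=u^{?}\,y_{2k},\qquad g_{s_k+N}=u^{?}\,y_{2k+1},\qquad g_i=0\ \text{ for all other }i .
\]
Here and below, $u^?$ stands for the power of $u$ that gives the correct degree. Let $\varphi\colon\BP_*\ra R_*$ be the composite of $\eta_R$ with the map $\BP_*\BP\ra R_*$ of left $\BP_*$--algebras which sends $t_i$ to $g_i$. Then property (1) of Theorem \ref{thm:etale} holds by construction.

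\subsection{Proof of Theorem \ref{thm:etale}}

We work modulo $p$. The ring $R_*/p$ is the union of the smooth $\F_p$--algebras
\begin{align*}
T_0&=(C_*/p)[v_{N+1},v_{N+2},y_1],\\
T_k&=T_{k-1}[v_{s_k+1},\ldots,v_{s_k+N},\,y_{2k},\,y_{2k+1}].
\end{align*}
Note that $y_k\in T_{k-1}$. It follows that $T_k$ contains $v_a$ for all $a\leq s_{k+1}$. It also contains $g_i$ for all $i<s_{k+1}$, so by \eqref{eq:triangular} it contains $\varphi(v_a)$ for all $a\leq s_{k+1}$.

We claim that there are homogeneous elements $h_k\in T_k$ such that for every $k\geq0$ the elements
\begin{equation}\label{eq:coords}
\varphi(v_1),\ldots,\varphi(v_{s_{k+1}}),\quad y_1,\quad h_1,\ldots,h_k,\quad\text{and $u$ in case (a),}
\end{equation}
are coordinates of $T_k$. This is clear for $k=0$, because $\varphi(v_a)=v_a$ modulo $p$ for $a\leq s_1$.

Let $k\geq1$ and assume the claim for $k-1$. We abbreviate
\[
s=s_k,\qquad w_j=w_{k,j},\qquad g=g_s,\qquad g'=g_{s+N},\qquad a=v_1^{p^{s+N}}.
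\]
Let $\partial$ be the differential of $T_k$ relative to $T_{k-1}$. The module $\Omega_{T_k/T_{k-1}}$ is free on $\partial v_{s+1},\ldots,\partial v_{s+N}$, $\partial g$ and $\partial g'$. As $y_k$ and the $w_j$ lie in $T_{k-1}$, formula \eqref{eq:y} gives
\begin{equation}\label{eq:relation}
\sum_{j=1}^{N+1}w_j\,\partial v_{s+j}=0 .
\end{equation}

For $j\leq N$ formula \eqref{eq:triangular} shows that $\partial\varphi(v_{s+j})-\partial v_{s+j}$ is a linear combination of $\partial g$ and of the $\partial v_{s+i}$ with $i<j$. Therefore
\begin{equation}\label{eq:basis}
\partial\varphi(v_{s+1}),\;\ldots,\;\partial\varphi(v_{s+N}),\;\partial g,\;\partial g'
\end{equation}
is another basis. We express the form
\[
\omega=\sum_{j=1}^{N+1}w_j\,\partial\varphi(v_{s+j})
\]
in terms of it.

We have $g_i=0$ for $i\leq N+1$, and $T_{k-1}$ contains the $v_b$ with $b\leq s$ and the $g_i$ with $i<s$. Thus Lemma \ref{lem:unit} applies and gives
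\[
\partial\varphi(v_{s+j})\equiv\partial v_{s+j}-v_j^{p^s}\,\partial g\mod v_1
\qquad(1\leq j\leq N+1).
\]
Together with \eqref{eq:w} and \eqref{eq:relation} this implies $\omega\equiv-\partial g$ modulo $v_1$. The form $\partial g'$ occurs only in $\partial\varphi(v_{s+N+1})$, and by the last claim of Lemma \ref{lem:unit} its coefficient there is $-a$. So modulo the first $N$ elements of \eqref{eq:basis} we have
\begin{equation}\label{eq:omega}
\omega\equiv-\kappa\,\partial g-w_{N+1}\,a\,\partial g',\qquad\text{with }\kappa\equiv1\mod v_1 .
\end{equation}

Let $D$ be the $T_{k-1}$--linear derivation of $T_k$ which annihilates $\varphi(v_{s+1}),\ldots,\varphi(v_{s+N})$ and satisfies
\[
Dg=a,\qquad Dg'=-\kappa/w_{N+1}.
\]
By \eqref{eq:omega} it annihilates $\varphi(v_{s+N+1})$ as well. The elements $\kappa$ and $a$ generate the unit ideal. Hence the kernel of the map $\Omega_{T_k/T_{k-1}}\ra T_k$ given by $D$ is free on $\omega$ and the first $N$ elements of \eqref{eq:basis}. As $w_{N+1}$ is a unit, it is also free on $\partial\varphi(v_{s+1}),\ldots,\partial\varphi(v_{s+N+1})$.

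Let $F_1,\ldots,F_m$ consist of the coordinates \eqref{eq:coords} of $T_{k-1}$ together with $\varphi(v_{s+1}),\ldots,\varphi(v_{s+N+1})$. Since $T_k$ is polynomial over $T_{k-1}$, the assumptions of Lemma \ref{lem:nagata} are satisfied. The lemma provides $h_k$, and the claim follows.

We now extend $\varphi$ to $A_*=\BP_*[x_1,x_2,\ldots]$. In case (a) choose one generator whose degree $2e$ has $e$ prime to $p$; we can take $e=1$ for odd $p$ and $e=5$ for $p=2$. Send this generator to $u^e$. In all cases, choose a bijection between the remaining generators and the list $y_1,h_1,h_2,\ldots$, and send each generator to a homogeneous lift of $u^?$ times its partner.

These modifications by powers of $u$ keep \eqref{eq:coords} a system of coordinates. Indeed, in case (a) the form $d(u^e)$ is a unit multiple of $du$, and in the other cases $du$ lies in the span of $dv_1,\ldots,dv_N$.

Let $A_k\subset A_*/p$ be the polynomial algebra on the generators that correspond to the elements of \eqref{eq:coords}. Then $A_k\ra T_k$ is \'etale for every $k$, and the colimit of these maps is $A_*/p\ra R_*/p$. \qed

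\subsection{Proof of Theorem \ref{thm:main}}

By Theorem \ref{thm:etale} and Proposition \ref{prop:lift} there is an $E_\infty$ $A$--algebra $E$ with $E_*\cong R_*$, whose unit induces $\varphi$. The composite $\BP\ra A\ra E$ is a $p$--typical orientation. Its formal group law is strictly isomorphic to the standard one over $R_*$. After changing the orientation by this isomorphism we obtain a map of ring spectra $\BP\ra E$ which induces the standard map $\BP_*\ra R_*$.

As $R_*$ is flat over $\BP_*$, the multiplicative homology theory of $E$ is $R_*\otimes_{\BP_*}\BP_*(-)$. An evenly graded Landweber exact algebra determines its representing spectrum and the multiplication on it up to homotopy \cite[Theorem 2.8 and Proposition 2.20]{HS}. Therefore $E$ is equivalent as a ring spectrum to the spectrum in the theorem. \qed

\section{Other examples}\label{sec:examples}

Localizations of an $E_\infty$ ring spectrum at homotopy classes are again $E_\infty$, and so are its Bousfield localizations.

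\begin{example}\label{ex:units}
Part (c) of Theorem \ref{thm:main} applies to $v_1^{-1}\BP$. It also applies to $(v_nv_{n+1})^{-1}\BP$ for every $n\geq1$, because the unit $v_{n+1}/v_n^p$ has degree $2p-2$.
\end{example}

\begin{proof}[Proof of Corollary \ref{cor:stalk}]
For $1\leq n<\infty$ neither $v_n$ nor $v_{n+1}$ lies in $I_n$. Hence $\BP_{I_n}$ is a localization of $(v_nv_{n+1})^{-1}\BP$. The spectrum $\BP_{I_0}$ is a localization of $v_1^{-1}\BP$. All of these are $E_\infty$ by Example \ref{ex:units}.

Every homogeneous element outside $I_\infty$ is a unit, so $\BP_{I_\infty}=\BP$. This spectrum is not $E_\infty$ by \cite{La,Se}.
\end{proof}

\begin{example}
Let $\mathfrak p$ be a homogeneous prime ideal of $\BP_*$ which does not contain all the $v_n$. Then $\BP_{\mathfrak p}[u^{\pm1}]$ is an $E_\infty$ $\MU$--algebra by part (a). By part (b), so is the extension of $L_{K(n)}\BP$ obtained by adjoining a root $u$ of $v_n$ of degree $2$.
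\end{example}

\begin{rem}
The orientations in parts (a) and (b) are not $p$--typical, since the generators $x_i$ do not map to zero. This cannot be avoided. Sukarto \cite{Su} has shown that a $p$--typical orientation of a ring spectrum with non-trivial $K(1)$--localization is never an $H_\infty$--map, confirming a conjecture of Johnson and Noel \cite{JN}.
\end{rem}

\begin{rem}\label{rem:root}
For $n\geq2$ there is no map $M_*\ra v_n^{-1}\BP_*$ that is ind-\'etale modulo $p$. Such a map would identify the K\"ahler differentials of the two rings after base change to the graded field $\F_p[v_n^{\pm1}]$. Modulo $|v_n|$, the degrees of the $dv_a$ represent only $n$ residue classes. The degrees of the polynomial generators of $M_*$ represent $(p^n-1)/(p-1)$ classes, and this number is larger than $n$.

This is a limitation of the method and not an obstruction. Whether $v_n^{-1}\BP$ itself is $E_\infty$ for $n\geq2$ is left open.
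\end{rem}

\end{document}
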